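\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1in,vmargin=.75in]{geometry}
\usepackage{algorithm,algpseudocode}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\mix}{mix}
\DeclareMathOperator{\off}{off}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\tr}{tr}
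\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{\bf Exact Phase Retrieval from Four Coded Diffraction Patterns\\ via Leave-One-Out Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Phase retrieval from coded diffraction patterns seeks a signal in $\CC^n$ from the Fourier intensities of a few randomly masked copies of it. A handful of masks is enough in experiments, whereas the existing guarantees for efficient recovery use at least order $\log n$ independent masks. We prove that four suffice. For every fixed signal satisfying a mild flatness condition, a polynomial-time algorithm recovers it exactly, with high probability, from four masks with independent uniform phases. Only a vanishing fraction of the fourth pattern is needed, so the number of measurements is $(3+o(1))n$. Two patterns fail to determine almost every signal. The main tool is a \emph{block-wise leave-one-out} estimate, which shows that a nonlinear iteration reusing the same three masks behaves as if it received new masks at every step. The fourth mask is left out of the iteration. It supplies the starting point and turns approximate recovery into exact recovery.
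\end{abstract}

\section{Introduction}
Let $x\in\CC^n$ be an unknown signal and let $F$ be the unitary discrete Fourier transform. Suppose we record
\begin{equation}\label{eq:cdp}
y_j=|FD_jx|^2,\qquad 1\le j\le L,
\end{equation}
where each $D_j$ is a known diagonal matrix, called a mask, and the modulus is taken entrywise. How large must $L$ be before $x$ can be computed up to a global phase? The vectors $y_j$ are called coded diffraction patterns. They model imaging experiments in which a modulator is placed next to the sample and the detector sees only far-field intensities~\cite{CESV13,CLS15,F12}. We study the following setting.

\paragraph{Random phase masks:} The diagonal entries of the masks are independent and uniform on the unit circle. This is the usual model of a random phase plate~\cite{F12,MDXMW21}.

\paragraph{Flat signals:} The signal is deterministic, and no pixel is far brighter than the average:
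\begin{equation}\label{eq:flat}
\|x\|_\infty\le\kappa\,\frac{\|x\|}{\sqrt n},\qquad \kappa:=\exp\big((\log n)^{1/6}\big).
\end{equation}
The factor $\kappa$ grows faster than every power of $\log n$. Thus~\eqref{eq:flat} covers images of bounded dynamic range, as well as all but a vanishing fraction of the unit sphere. Some assumption on $x$ is unavoidable. With phase masks, all standard basis vectors produce the same patterns. With the erasure masks of~\cite{GKK17}, telling them apart takes order $\log n$ patterns.

\vskip0.25cm
If the measurement vectors are independent and Gaussian, then $O(n)$ intensities suffice for efficient recovery~\cite{CC17}. The counterpart for~\eqref{eq:cdp} is $L=O(1)$, and this is what the experiments in~\cite{CLS15,CLS15b} show. The obstacle to a proof is that the $n$ measurements in a pattern share only $n$ random variables. Matrix concentration across masks costs a factor $\log n$, and so does drawing new masks for each step of an iteration. To our knowledge, the following question has remained open since~\cite{CLS15}, even for randomly drawn signals:
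\[
\emph{\text{Does a constant number of random masks allow exact recovery in polynomial time?}}
\]
We answer it affirmatively in the setting above.

\subsection{Related works and our contribution}
Cand\`es, Li and Soltanolkotabi proved that PhaseLift~\cite{CLS15} and Wirtinger flow~\cite{CLS15b} succeed with $O(\log^4n)$ independent masks. Gross, Krahmer and Kueng~\cite{GKK17} reduced the count for PhaseLift to $O(\log^2n)$. These theorems use masks of non-constant modulus and allow arbitrary signals. Recent work studies stability and the nonconvex landscape~\cite{CJWX26}, and the Gauss--Newton method, for which~\cite{HW26} initializes with $O(\log^2n)$ masks. Every polynomial-time guarantee for independent masks that we know of requires at least order $\log n$ of them.

Constant mask counts are known for related tasks. Two oversampled random patterns give uniqueness~\cite{F12}, and alternating projections converge locally in that setting~\cite{CFL18}. Neither result is a global algorithm. One can also \emph{design} interferometric masks that reveal relative phases directly~\cite{CESV13,BCM14}, and three such masks recover generic signals~\cite{CESV13}. This approach does not apply to independent masks.

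Our iteration is a form of orthogonal, or vector, approximate message passing~\cite{MP17,RSF19}. For phase retrieval with Haar matrices, such methods are predicted to succeed above about $2.27n$ measurements, and simulations suggest that Fourier-type matrices behave in the same way~\cite{MLKZ20,MDXMW21}. Rigorous universality results for structured matrices~\cite{DB22,DLS23,WZF24} describe a fixed number of iterations. They provide neither a starting point correlated with the signal nor exact recovery.

Our approach is similar in spirit to Ling's analysis of spectral group synchronization~\cite{L22}, which extends~\cite{AFWZ20,ZB18}. There, one block of randomness is left out, the estimator is shown to barely notice, and this yields control of each block of the estimator. Leave-one-out arguments have also been used for Gaussian phase retrieval~\cite{MWCC20} and for message passing with independent matrix entries~\cite{BHX25}. In those settings the part left out is an entire independent row or column. In ours it is a single phase.

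Our contribution has two parts. First, we prove exact polynomial-time recovery from three patterns and any $n/\log n$ prescribed intensities of a fourth. For flat signals, this replaces order $n\log n$ measurements by $(3+o(1))n$. Second, we prove a state evolution for coded diffraction patterns that holds for a deterministic signal and a growing number of iterations. We use several known devices along the way. The final convex program is PhaseMax~\cite{BR17,GS18}. A spectral start is analyzed through an artificial linear stage in~\cite{MV21}. Stein's method is combined with derivative estimates in~\cite{C09}.

\subsection{Organization}
Section~\ref{s:prelim} describes the model and the algorithm. Section~\ref{s:main} states the results and outlines the argument, and Section~\ref{s:proof} contains the proofs. The published inequalities that we use are stated in the appendix.

\subsection{Notation}
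We write $\lag u,v\rag=u^*v$, and $\odot$ is the entrywise product. The symbol $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is the Frobenius norm. The vector $x_J$ agrees with $x$ on $J$ and vanishes elsewhere. The standard basis vectors are $e_c$, and $E_c=e_ce_c^*$. Scalar functions act on vectors entrywise. We set $\ell:=\log\kappa=(\log n)^{1/6}$ and assume throughout that $n$ is large. The positive constants $C$ and $c_0$ may change from line to line, and $a\lesssim b$ means $a\le Cb$.

\section{Preliminaries}\label{s:prelim}
Pixels $a,b,c$ range over a finite abelian group of order $n$, and frequencies $\omega$ range over its characters. We take $F_{\omega a}=n^{-1/2}\overline{\omega(a)}$, which covers the discrete Fourier transform in any dimension. The model is
\begin{equation}\label{model}\tag{CDP}
D_j=\diag(e^{\ii\theta_{j,a}}),\qquad U_j=FD_j,\qquad z_j=U_jx,\qquad y_j=|z_j|^2,\qquad 1\le j\le4,
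\end{equation}
where the $\theta_{j,a}$ are independent and uniform on $[0,2\pi)$. We observe $y_1,y_2,y_3$, and the entries of $y_4$ in a fixed set $\Omega$ with $|\Omega|\ge n/\log n$. The entries of $y_1$ sum to $\|x\|^2$, so we normalize $\|x\|^2=n$. Then~\eqref{eq:flat} reads $\|x\|_\infty\le\kappa$.

The core of the algorithm keeps one estimate $v_j^t$ for each of the first three masks. It starts from $v_1^0=v_2^0=v_3^0=v^0$ and iterates
\begin{equation}\label{eq:it}
u_j^t=U_jv_j^t,\qquad m_j^t=U_j^*f_t(u_j^t,z_j),\qquad v_j^{t+1}=\frac12\sum_{k\in\{1,2,3\}\setminus\{j\}}m_k^t .
\end{equation}
Mask $j$ is left out of the sum that forms $v_j^{t+1}$. A step can be computed from the data whenever $f_t$ depends on $z$ only through $|z|^2$.

We call $G:\CC^2\to\CC$ \emph{equivariant} if $G(e^{\ii\beta}u,e^{\ii\beta}z)=e^{\ii\beta}G(u,z)$ for all real $\beta$. Its real differential in $u$ is the map $G_u:\xi\mapsto(\partial_uG)\xi+(\bar\partial_uG)\bar\xi$, where $\partial_u$ and $\bar\partial_u$ are the Wirtinger derivatives. The map $G_z$ is defined in the same way. Let $\sZ$ and $\zeta$ be independent standard complex Gaussian variables.

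\begin{definition}\label{def:adm}
A smooth equivariant function $f$ is \emph{admissible with constant $C_0\ge2$} if $\|f_u\|\le C_0$ and all its derivatives of orders $0$ to $4$ are bounded by $C_0(1+|u|+|z|)$. For $\alpha\in\{0,1\}$ and $\tau\ge0$, put $\sU=\alpha\sZ+\sqrt\tau\,\zeta$. We say that $f$ \emph{sends $(\alpha,\tau)$ to $\tau'$} if
\[
\E\,\partial_uf(\sU,\sZ)=0,\qquad \E\,\bar\sZ f(\sU,\sZ)=\alpha,\qquad \E|f(\sU,\sZ)-\alpha\sZ|^2=2\tau'.
\]
\end{definition}
In that case $\E|f|^2=\alpha^2+2\tau'$, and Gaussian integration by parts gives $\E\,\partial_zf=\alpha$. The functions we need are constructed in Section~\ref{ss:scalar}.

\begin{lemma}\label{lem:f}
There are absolute constants $C_0$ and $\bar\tau$, smooth compactly supported real functions $\varphi$ and $\psi$, and admissible functions with constant $C_0$ as follows.
\begin{itemize}
\item[(a)] $f^{\rm lin}(u,z)=\varphi(|z|^2)u$ sends $(0,\tau)$ to some $\tau'\le0.6\tau$. For $\tau\in[0,\bar\tau]$, it sends $(1,\tau)$ to some $\tau'\in(0,\bar\tau]$.
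\item[(b)] For each $\tau\in(0,\bar\tau]$, a function $f^{[\tau]}$ of $u$ and $|z|^2$ sends $(1,\tau)$ to some $\tau'\in(0,0.8\tau]$.
\item[(c)] $f^{\rm tan}(u,z)=u-2\psi(|z|^2)\,z\re(\bar zu)$ sends $(0,\tau)$ to some $\tau'\le0.6\tau$.
\end{itemize}
\end{lemma}

Let $\mathcal L_{t,j}$ be the linear map $v^0\mapsto v_j^t$ obtained by using $f^{\rm lin}$ at every step. Let $\mathcal T_t$ be the real-linear map $v^0\mapsto v_1^t$ obtained by using $f^{\rm tan}$ at every step. The latter appears only in the analysis. From the fourth pattern we form
\begin{equation}\label{eq:Y}
Y=U_4^*\diag(\varpi)U_4,\qquad \varpi_\omega=\frac n{|\Omega|}(y_{4,\omega}-1)\,1_{\omega\in\Omega}.
\end{equation}
Algorithm~\ref{algo} has parameters $T_i=\lceil A_i\ell\rceil$ for $i=0,1,2$ and $\epsilon=\kappa^{-A_3}$, where the $A_i$ are absolute constants.

\begin{algorithm}[h!]
\caption{Phase retrieval from four masks}\label{algo}
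\begin{algorithmic}[1]
\State Let $\Pi$ be the projection onto the left singular vectors of $\mathcal L_{T_0,1}$ with singular values above $1/2$. Obtain $Q$ from $\Pi$ by setting to zero every row of norm greater than $\epsilon$.
\State Compute the top eigenvalue $\lambda$ of $Q^*YQ$ and a unit eigenvector $\xi$. Set $\widehat v^{\,0}=\sqrt{n/\lambda}\,YQ\xi$.
\State Run~\eqref{eq:it} from $\widehat v^{\,0}$, with $f_t=f^{\rm lin}$ for $T_1$ steps and then $f_t=f^{[\tau_t]}$ for $T_2$ steps. Here $\tau_0=0$, and $f_t$ sends $(1,\tau_t)$ to $\tau_{t+1}$. Let $\widehat x$ be the final value of $v_1$.
\State Output a maximizer of $\re\lag\widehat x,w\rag$ subject to $|(U_jw)_\omega|^2\le y_{j,\omega}$ for all observed $(j,\omega)$.
\end{algorithmic}
\end{algorithm}

Besides matrix products, the algorithm uses two spectral decompositions and one second-order cone program. As is customary, we count these as polynomial-time operations on real numbers.

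\section{Main theorem}\label{s:main}
\subsection{Main results}

\begin{theorem}[Exact recovery from four masks]\label{thm:main}
There are absolute constants $A_0,\dots,A_3$ and $C$ with the following property. Let $x\ne0$ be any fixed signal satisfying~\eqref{eq:flat}, and let $\Omega$ be any fixed set of at least $n/\log n$ frequencies. Under the model~\eqref{model}, with probability at least $1-C/\kappa$, the output of Algorithm~\ref{algo} equals $e^{\ii\beta}x$ for some real $\beta$.
\end{theorem}

A standard degree argument shows that the number of masks is nearly minimal.

\begin{proposition}\label{prop:two}
Let $n\ge2$ and let $U_1,U_2$ be any unitary matrices. For almost every $x\in\CC^n$ there is a vector $x'$, not a multiple of $x$, with $|U_1x'|=|U_1x|$ and $|U_2x'|=|U_2x|$.
\end{proposition}

\begin{remark}
Theorem~\ref{thm:main} is asymptotic, and we have not optimized its constants or its failure probability. It concerns one fixed signal at a time, as do the guarantees in~\cite{CLS15,GKK17}. We do not know whether the $o(n)$ intensities from the fourth mask can be dropped.
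\end{remark}

The second result describes the iteration~\eqref{eq:it}.

\begin{theorem}[State evolution with reused masks]\label{thm:se}
Fix $A$ and $C_0$. Let $T\le A\ell$, $\alpha\in\{0,1\}$ and $\tau_0,\dots,\tau_T\in[0,A]$. For each $t<T$, let $f_t$ be admissible with constant $C_0$ and send $(\alpha,\tau_t)$ to $\tau_{t+1}$. Define
\[
\mathrm{err}_t(v)=\big|n^{-1}\lag x,v\rag-\alpha\big|+\big|n^{-1}\|v\|^2-\alpha^2-\tau_t\big|.
\]
Suppose that $x$ and $v^0$ are deterministic, with $\|x\|^2=n$, $\|x\|_\infty\le\kappa$, $\|v^0\|_\infty\le\kappa$ and $\mathrm{err}_0(v^0)\le n^{-1/4}$. Then, for $n\ge n_0(A,C_0)$,
\[
\E\,\mathrm{err}_t(v_j^t)\le n^{-1/5},\qquad 0\le t\le T,\quad 1\le j\le3.
\]
\end{theorem}

\subsection{The sketch of proof: leaving out a phase and leaving out a mask}
If $v_j^t$ were independent of $D_j$, each pair $(u^t_{j,\omega},z_{j,\omega})$ would be a sum of independent terms, and Theorem~\ref{thm:se} would follow from the central limit theorem. However, $D_j$ feeds back into $v_j^t$ after two steps. We therefore ask how $v_j^t$ responds when the single phase $\theta_{j,c}$ is changed. It is convenient to make this leave-one-out comparison infinitesimally. The response is a sum of columns of products
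\[
(U_{j_1}^*B_1U_{j_1})(U_{j_2}^*B_2U_{j_2})\cdots(U_{j_r}^*B_rU_{j_r}),\qquad j_i\ne j_{i+1},
\]
where the $B_i$ are block-diagonal, with $2\times2$ real blocks that depend on all the masks. The operator norm of such a product is not small, so we need a \emph{block-wise} bound. We obtain it by induction on $r$. The response of one block to the phases is controlled by blocks of shorter products, and its mean is controlled by the symmetries of the masks.

Theorem~\ref{thm:se} implies that $\mathcal L_{t,j}$ and $\mathcal T_t$ have few large singular values. It does not exclude such values, and this is why we leave out the fourth mask. The exceptional directions form a space of dimension $n/\kappa^{C}$ that is independent of $D_4$. On so small a space, a single mask is heavily oversampled and logarithmic losses do no harm. Applied to $\mathcal L_{t,j}$, this gives the starting point. Applied to $\mathcal T_t$, it gives the injectivity needed in the last step.

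\section{Proofs}\label{s:proof}
\subsection{Proof of Theorem~\ref{thm:main}}
We use Theorem~\ref{thm:se} and three supporting results. The first follows directly from it.

\begin{lemma}\label{lem:frob}
For fixed $A$ and $t\le A\ell$, we have $\E\|\mathcal L_{t,j}\|_F^2+\E\|\mathcal T_t\|_F^2\lesssim0.6^t\,n$. Here $\mathcal T_t$ is regarded as a $2n\times2n$ real matrix.
\end{lemma}
\begin{proof}
Let $v^0$ have independent uniform unimodular entries, independent of the masks. Averaging over $v^0$ turns $\|\mathcal L_{t,j}v^0\|^2$ into $\|\mathcal L_{t,j}\|_F^2$, and $\|\mathcal T_tv^0\|^2$ into $\frac12\|\mathcal T_t\|_F^2$. With probability at least $1-n^{-1/2}$ we have $|\lag x,v^0\rag|\le n^{3/4}$. For such $v^0$, apply Theorem~\ref{thm:se} with $(\alpha,\tau_0)=(0,1)$ and Lemma~\ref{lem:f}. For the other $v^0$, use that both maps have norm at most $C_0^t$. The resulting bound is $(0.6^t+n^{-1/5}+C_0^{2t}n^{-1/2})n\lesssim0.6^tn$.
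\end{proof}

The other two are proved in Sections~\ref{ss:fresh} and~\ref{ss:inj}.

\begin{lemma}\label{lem:Y}
We have $\E Y=n^{-1}(xx^*-\diag|x|^2)$, and $\|Y\|\le\kappa$ with probability at least $1-1/n$. For fixed unit vectors $w$ and $w'$,
\begin{equation}\label{eq:iso}
\|\lag w,(Y-\E Y)w'\rag\|_{L^{\log n}}\le\kappa^2n^{-1/2}.
\end{equation}
If $Q$ is a fixed $n\times n$ matrix with $\|Q\|\le1$ whose rows have norm at most $\epsilon$, where $\epsilon\ge n^{-1/4}$, then
\begin{equation}\label{eq:QYQ}
\E\|Q^*(Y-\E Y)Q\|\le\kappa^3\epsilon.
\end{equation}
\end{lemma}

\begin{theorem}[Injectivity of the linearized measurements]\label{thm:inj}
Let $R_jh=\re(\bar z_j\odot U_jh)$. There is an absolute constant $B$ such that, with probability $1-O(1/\kappa)$, every $h$ with $\im\lag x,h\rag=0$ satisfies
\begin{equation}\label{eq:inj}
\sum_{j=1}^3\|R_jh\|_1+\sum_{\omega\in\Omega}\big((R_4h)_\omega\big)_+\ \ge\ \kappa^{-B}\sqrt n\,\|h\|.
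\end{equation}
\end{theorem}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:main}}]
Each event below has probability $1-O(1/\kappa)$, by the results above and Markov's inequality. We will take $A_3\ge5$ and $0.6^{T_0}\le\epsilon^4/\kappa$.

\emph{Step 1.} By Lemma~\ref{lem:frob}, $\tr\Pi\le4\|\mathcal L_{T_0,1}\|_F^2\le\epsilon^4n$. Hence the set $J$ of deleted rows has $|J|\le\epsilon^2n$, and $\|x_J\|\le\kappa\epsilon\sqrt n$. Put $v=\mathcal L_{T_0,1}x$. Theorem~\ref{thm:se} with $(\alpha,\tau_0)=(1,0)$ gives $|\lag x,v\rag|\ge0.9n$ and $\|v\|\lesssim\sqrt n$. The definition of $\Pi$ gives $\|(I-\Pi)v\|\le\sqrt n/2$. Thus $|\lag\Pi x,v\rag|\ge0.4n$, and
\[
\mu:=n^{-1/2}Q^*x=n^{-1/2}\Pi(x-x_J)\qquad\text{satisfies}\qquad c_0\le\|\mu\|\le1.
\]

\emph{Step 2.} The matrix $Q$ is independent of $D_4$, so Lemma~\ref{lem:Y} gives $\|Q^*YQ-\mu\mu^*\|\lesssim\kappa^4\epsilon$. By the Weyl and Davis--Kahan theorems, $\lambda>0$ and
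$\|e^{-\ii\beta}\xi/\sqrt\lambda-\mu/\|\mu\|^2\|\lesssim\kappa^4\epsilon$ for some $\beta$. Let $p=Q\mu/\|\mu\|^2$. This vector is independent of $D_4$, and it satisfies $\|p\|\lesssim1$ and $\lag x,p\rag=\sqrt n$. Using the formula for $\E Y$ and the bound on $\|Y\|$, we get
\[
\big\|e^{-\ii\beta}\widehat v^{\,0}-x-\sqrt n\,(Y-\E Y)p\big\|\lesssim\kappa^5\epsilon\sqrt n .
\]
Conditionally on the first three masks, apply~\eqref{eq:iso} to each row of $\mathcal L_{T_1,j}$. The conditional mean of $n\|\mathcal L_{T_1,j}(Y-\E Y)p\|^2$ is then $O(\kappa^4\|\mathcal L_{T_1,j}\|_F^2)$. With Lemma~\ref{lem:frob}, this yields
\[
\max_j\big\|e^{-\ii\beta}\mathcal L_{T_1,j}\widehat v^{\,0}-\mathcal L_{T_1,j}x\big\|\lesssim\big(\kappa^3\,0.6^{T_1/2}+C_0^{T_1}\kappa^5\epsilon\big)\sqrt n .
\]

\emph{Step 3.} Compare the algorithm with the run of~\eqref{eq:it} that uses the same functions and starts from $v^0=x$. The last display bounds their distance after $T_1$ steps. Each later step commutes with a global phase and enlarges the distance by a factor of at most $C_0$. By Theorem~\ref{thm:se} and Lemma~\ref{lem:f}, the comparison run satisfies $\E\|v_1^{T_1+T_2}-x\|^2\lesssim0.8^{T_2}n$. Therefore
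\[
n^{-1/2}\|\widehat x-e^{\ii\beta}x\|\lesssim\kappa\,0.8^{T_2/2}+C_0^{T_2}\kappa^3\,0.6^{T_1/2}+C_0^{T_1+T_2}\kappa^5\epsilon .
\]
Choose $A_2$, $A_1$, $A_3$ and $A_0$ large enough, in this order. Then the left side is at most $\rho:=\kappa^{-B-1}$.

\emph{Step 4.} The data and~\eqref{eq:inj} are unaffected by a global phase, so assume $\beta=0$. Let $w$ be a maximizer. Feasibility gives $\|w\|^2\le n$, and optimality gives $\re\lag\widehat x,w-x\rag\ge0$. Hence
\[
\|w-x\|^2\le2\re\lag x,x-w\rag\le2\rho\sqrt n\,\|w-x\|.
\]
Now replace $x$ by its unimodular multiple closest to $w$, and put $h=w-x$. Then $\im\lag x,h\rag=0$ and $\|\widehat x-x\|\le5\rho\sqrt n$, and still $\re\lag\widehat x,h\rag\ge0$. Feasibility implies $(R_jh)_\omega\le0$ for every observed $(j,\omega)$. Since the entries of $R_jh$ sum to $\re\lag x,h\rag$, Theorem~\ref{thm:inj} gives
\[
\kappa^{-B}\sqrt n\,\|h\|\le-3\re\lag x,h\rag\le3\re\lag\widehat x-x,h\rag\le15\rho\sqrt n\,\|h\|.
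\]
This forces $h=0$.
\end{proof}

\subsection{Leaving out one phase: proof of Theorem~\ref{thm:se}}
{\bf\underline{Roadmap}:} Lemma~\ref{lem:crude} gives crude bounds on the iterates. Lemmas~\ref{lem:off} and~\ref{lem:diag} are the block-wise estimates. Lemma~\ref{lem:stein} converts them into an approximate Gaussian integration by parts, and an induction on $t$ finishes the proof. Constants in this subsection depend only on $A$ and $C_0$.

We identify $\CC$ with $\RR^2$. A real-linear operator $W$ on $\CC^n$ is then an array of $2\times2$ blocks $W_{ab}$, with operator norms $|W_{ab}|$. The squared norms along a block row or block column sum to at most $2\|W\|^2$. We write $\partial_{jc}=\partial/\partial\theta_{j,c}$, and $\nabla$ is the gradient in all the phases. For a random vector $w$, the random variable $\Lip(w)$ is the operator norm of its Jacobian in the phases.

Let $\mathcal G$ be the class of smooth equivariant functions whose derivatives of orders $0,1,2$ are bounded by $C_1(1+|u|+|z|)^2$, where $C_1=C_1(A,C_0)$ is large. A \emph{factor with label $j$} is an operator
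\[
X=\Delta\,U_j^*\diag\big(G_\bullet(u_j^t,z_j)\big)U_j,\qquad G\in\mathcal G,\quad\bullet\in\{u,z\},\quad t\le T,
\]
where $\Delta$ is a deterministic complex diagonal matrix with $\|\Delta\|\le1$. A \emph{word} is a product $W=X_1\cdots X_r$ of $r\le T+1$ factors, and the empty word is $I$. If the labels are $j_1,\dots,j_r$, we put $\widetilde W=D_{j_1}WD_{j_r}^*$.

\paragraph{Symmetries.} Multiply $D_j$ by $e^{\ii\beta}\diag(\omega_0)$, where $\omega_0$ is a character. This preserves the law of the masks, and it multiplies $U_j$ on the left by $e^{\ii\beta}$ times a frequency shift. By equivariance, all vectors $v_k^t$ and $m_k^t$, and all factors, are unchanged. We record three consequences.
\begin{itemize}
\item[(S1)] The vectors $z_j$, $u_j^t$ and $G(u_j^t,z_j)$ have mean zero. The laws of $(u^t_{j,\omega},z_{j,\omega})$ and of $|(U_jW)_{\omega b}|$ do not depend on $\omega$.
\item[(S2)] $\E\widetilde W_{ab}=0$ for $a\ne b$, and $\E\widetilde W_{cc}$ is multiplication by a complex number.
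\item[(S3)] $\E\widetilde W=0$ if $j_1\ne j_r$.
\end{itemize}
For (S2), write $\widetilde W_{ab}$ as $\xi\mapsto\gamma\xi+\gamma'\bar\xi$ and apply the same transformation to all the masks. It multiplies $\gamma$ by $\omega_0(a-b)$ and $\gamma'$ by $e^{2\ii\beta}\omega_0(a+b)$. For (S3), change the sign of $D_{j_1}$.

\begin{lemma}\label{lem:crude}
Let $\Lambda_t$ be the maximum of $\kappa$, $\|w\|_\infty$ and $\Lip(w)$ over $w\in\{z_j,u_j^s,v_j^s: j\le3,\ s\le t\}$. Then $\Lambda:=\Lambda_T$ satisfies $\|\Lambda\|_{L^q}\le e^{C\ell^2}$ for $q=\log^2n$.
\end{lemma}
\begin{proof}
By~\eqref{eq:poincare}, a mean-zero vector $w$ satisfies $\|\,\|w\|_\infty\|_{L^q}\lesssim\sqrt q\,\|\Lip(w)\|_{L^q}$. We have $\Lip(z_j)\le\kappa$ and $\Lip(u_j^t)\le\Lip(v_j^t)+\|v_j^t\|_\infty$. So (S1) gives $\|\Lambda_0\|_{L^q}\lesssim\sqrt q\,\kappa$.

The vector $D_jm_j^t=F^*f_t(u_j^t,z_j)$ has mean zero, and admissibility gives $\Lip(D_jm_j^t)\lesssim\kappa\Lambda_t$. This bounds $\|m_j^t\|_\infty$, and then $\Lip(m_j^t)\le\Lip(D_jm_j^t)+\|m_j^t\|_\infty$. Passing to $v_j^{t+1}$ and $u_j^{t+1}$, we obtain $\|\Lambda_{t+1}\|_{L^q}\le Cq\kappa\|\Lambda_t\|_{L^q}\le\kappa^2\|\Lambda_t\|_{L^q}$.
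\end{proof}

Each $m_j^t$ is a signed sum of the three vectors $v_k^{t+1}$, so $\|m_j^t\|_\infty\le3\Lambda$ for $t<T$. Below, $K$ denotes a quantity $\Lambda^{C\ell}$ and $\mathcal R$ denotes a quantity $e^{C\ell^4}$. In both, $C$ is independent of the word and of $t$. Every word has norm at most $K$. Moreover, $K\le e^{C\ell^3}$ outside an event of probability $e^{-\log^2n}$. In first-moment estimates we may therefore replace $K$ by $e^{C\ell^3}$. By Cauchy--Schwarz, the additive cost is at most $1/n$.

Define
\[
\mix(W)=\max_{k\le3,\,\omega,\,b}|(U_kW)_{\omega b}|,\qquad \off(W)=\max_{a\ne b}|W_{ab}|.
\]

\begin{lemma}\label{lem:off}
Every word satisfies $\|\mix(W)+\off(W)\|_{L^{\log n}}\le\mathcal Rn^{-1/2}$. Moreover, for $r\ge1$ and all $a,b$,
\begin{equation}\label{eq:grad}
|\nabla\widetilde W_{ab}|\le K\max_{W'}\big(\mix(W')+\off(W')\big)+K\sum_{i\ge2:\ j_{i-1}\ne j_i}|(X_i\cdots X_r)_{ab}|,
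\end{equation}
where $W'$ ranges over the prefixes and suffixes of $W$ of length less than $r$.
\end{lemma}
\begin{proof}
A factor $X$ with label $k$ satisfies
\[
\partial_{jc}X=1_{j=k}\,(X\,\ii E_c-\ii E_cX)+\Delta U_k^*\diag\big(\partial_{jc}G_\bullet(u_k^t,z_k)\big)U_k .
\]
So the derivative of a word has terms of two kinds.

A term of the first kind is $\pm W'\,\ii E_cW''$, where $W=W'W''$. At a cut between equal labels, the two such terms cancel. In $\widetilde W$, the terms with $W'$ or $W''$ empty cancel against the derivatives of the outer masks. Any other cut contributes to $|\nabla\widetilde W_{ab}|$ at most
\[
C\Big(\sum_c|W'_{ac}|^2|W''_{cb}|^2\Big)^{1/2}\le K\big(\off(W')+|W''_{ab}|\big),
\]
as we see by separating the term $c=a$.

In a term of the second kind, the derivative falls on the diagonal matrix in the factor preceding a suffix $W''$. Along any unit direction of the phases, this diagonal has a derivative of Euclidean norm at most $C\Lambda^3$. By Cauchy--Schwarz over the frequencies, the contribution is at most $K\mix(W'')$. This proves~\eqref{eq:grad}.

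The same computation applies to $U_kWD_{j_r}^*$. Now every surviving cut has $W''$ nonempty, and it contributes at most $K\mix(W')$. Hence
\begin{equation}\label{eq:grad2}
|\nabla(U_kWD_{j_r}^*)_{\omega b}|\le K\max_{W'}\mix(W').
\end{equation}

We turn to the means. By (S1), $\E|(U_kW)_{\omega b}|^2\le2\E\|W\|^2/n$. By (S2), $\E\widetilde W_{ab}=0$ for $a\ne b$. The outer masks do not change the norms of blocks. Put $q_r=(1+1/\ell)^{T+1-r}\log n$, so that $\log n\le q_r\lesssim\log n$. Let $M_r$ be the supremum of $\|\mix(W)+\off(W)\|_{L^{q_r}}$ over words of length at most $r$. Then $M_0=n^{-1/2}$. Apply~\eqref{eq:poincare} to each block, using~\eqref{eq:grad}, \eqref{eq:grad2} and H\"older's inequality. A maximum over $O(n^2)$ blocks costs only a constant in $L^{q_r}$. We get
\[
M_r\le e^{C\ell^3}n^{-1/2}+C\sqrt{q_r}\,\|K\|_{L^{(\ell+1)q_r}}M_{r-1}\le e^{C\ell^3}\big(n^{-1/2}+M_{r-1}\big).
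\]
Lemma~\ref{lem:crude} applies here because $C\ell^2\log n\le\log^2n$. Iterating at most $T+1$ times proves the lemma.
\end{proof}

Diagonal blocks are small only for centered factors, so we now keep track of the errors. Let $\sU_s=\alpha\sZ+\sqrt{\tau_s}\,\zeta$. Set $\delta_{-1}=n^{-1/4}$ and
\begin{align*}
\eta_t&=n^{-1/4}+\max_{s\le t}\Big(\big|n^{-1}\E\lag x,v_j^s\rag-\alpha\big|+\big|n^{-1}\E\|v_j^s\|^2-\alpha^2-\tau_s\big|\Big),&&t\le T,\\
\delta_t&=\eta_t+\max_{s\le t}\ \max_{H\in\{\partial_uf_s,\ \partial_zf_s,\ \bar zf_s,\ |f_s|^2\}}\big|\E H(u^s_{j,\omega},z_{j,\omega})-\E H(\sU_s,\sZ)\big|,&&t<T.
\end{align*}
These numbers do not depend on $j$ or $\omega$. The \emph{centered factors of time $s$} are
\[
P_j^s=U_j^*\diag\big((f_s)_u\big)U_j,\qquad N_j^s=U_j^*\diag\big((f_s)_z-\alpha\big)U_j,
\]
with the derivatives evaluated at $(u_j^s,z_j)$. Put $\dg(W)=n^{-1}\sum_c\E|W_{cc}|$.

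\begin{lemma}\label{lem:diag}
(a) A factor with $\Delta=I$ satisfies $\E|X_{cc}-\gamma_\bullet|\le\mathcal Rn^{-1/2}$, where $\gamma_\bullet=\E\,\partial_\bullet G(u^t_{j,\omega},z_{j,\omega})$.

(b) Suppose that consecutive labels of $W=X_1\cdots X_r$ differ, and that $X_2,\dots,X_r$ are centered factors of times at most $t$. If $r=1$, suppose the same of $X_1$. Then $\dg(W)\le\mathcal R\delta_t$.
\end{lemma}
\begin{proof}
(a) The complex-linear part of $\widetilde X_{cc}$ is $n^{-1}\sum_\omega\partial_\bullet G(u^t_{j,\omega},z_{j,\omega})$. So (S2) gives $\E\widetilde X_{cc}=\gamma_\bullet$. Since $|X_{cc}-\gamma_\bullet|=|\widetilde X_{cc}-\gamma_\bullet|$, the claim follows from~\eqref{eq:grad} and~\eqref{eq:poincare}.

(b) Let $d_r$ be the supremum of $\dg(W)$ over such words of length at most $r$. By (a), $d_1\le\delta_t+\mathcal Rn^{-1/2}$. For $r\ge2$, combine~\eqref{eq:poincare} for $q=1$ with Lemma~\ref{lem:off}. This gives
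\begin{equation}\label{eq:fluct}
\frac1n\sum_c\E|\widetilde W_{cc}-\E\widetilde W_{cc}|\le e^{C\ell^3}\big(d_{r-1}+\mathcal Rn^{-1/2}\big).
\end{equation}
If $j_1\ne j_r$, the means vanish by (S3).

If $j_1=j_r$, then $r\ge3$, and each mean $\E\widetilde W_{cc}$ is a complex number $\gamma_c$. Choose a unitary diagonal matrix $\Delta$ with $\Delta_{cc}\gamma_c=|\gamma_c|$. Cyclicity of the real trace gives
\[
2\sum_c|\gamma_c|=\E\tr(\Delta\widetilde W)=\E\tr W^\sharp,\qquad W^\sharp=X_r(\Delta X_1)X_2\cdots X_{r-1}.
\]
The end labels of $W^\sharp$ differ, so (S3) applies to it. Its first two labels agree, so the sum in~\eqref{eq:grad} involves only the words $X_i\cdots X_{r-1}$ with $i\ge2$. These are covered by $d_{r-1}$. Hence $n^{-1}\sum_c|\gamma_c|\le\dg(W^\sharp)$ is also bounded by the right side of~\eqref{eq:fluct}.

In both cases $d_r\le e^{C\ell^3}(d_{r-1}+\mathcal Rn^{-1/2})$. Iterating proves (b).
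\end{proof}

\begin{lemma}[Leave-one-out identity]\label{lem:stein}
Let $s\le t\le T$, $p\in\{x,v_j^t\}$ and $G\in\mathcal G$. Put $\gamma_\bullet=\E\,\partial_\bullet G(u^s_{j,\omega},z_{j,\omega})$. Then
\[
\big|\E\lag U_jp,G(u_j^s,z_j)\rag-\gamma_u\E\lag p,v_j^s\rag-\gamma_z\E\lag p,x\rag\big|\le n\mathcal R\delta_{t-1}.
\]
\end{lemma}
\begin{proof}
We first bound the response of the iterates to one phase. Differentiating~\eqref{eq:it} at a time $i<t$ gives
\[
\partial_{jc}m_k^i=P_k^i\,\partial_{jc}v_k^i+1_{k=j}\Big[P_j^i(\ii v^i_{j,c}e_c)+N_j^i(\ii x_ce_c)+\ii(\alpha x_c-m^i_{j,c})e_c\Big].
\]
Unroll this recursion, using $\partial_{jc}v^0=0$. For each $s\le t$, it expresses $\partial_{jc}v_j^s$ as a sum of $O(2^T)$ terms $W(\sigma_ce_c)$. Here $|\sigma_c|\lesssim\Lambda$, and the word $W$ does not depend on $c$. It consists of centered factors of times at most $t-1$, and its consecutive labels differ. Because mask $j$ is left out of the sum that forms $v_j^s$, the word $W$ is \emph{nonempty} and its first label is not $j$. Thus Lemma~\ref{lem:diag}(b) applies to $W$, and also to $XW$ for any factor $X$ with label $j$. We obtain
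\begin{equation}\label{eq:loo}
\frac1n\sum_c\E\Big(|(\partial_{jc}v_j^s)_c|+|(X\,\partial_{jc}v_j^s)_c|\Big)\le\mathcal R\delta_{t-1},\qquad s\le t.
\end{equation}

Now abbreviate $G=G(u_j^s,z_j)$ and $X_\bullet=U_j^*\diag(G_\bullet)U_j$. We have
$\lag U_jp,G\rag=\sum_ce^{-\ii\theta_{j,c}}\,\bar p_c\,(F^*G)_c$. Integrate the $c$th term by parts in $\theta_{j,c}$. Its expectation becomes
\[
-\ii\,\E\Big[\overline{\partial_{jc}p_c}\,(U_j^*G)_c+\bar p_c\Big((X_u\,\partial_{jc}v_j^s)_c+(X_u)_{cc}(\ii v^s_{j,c})+(X_z)_{cc}(\ii x_c)\Big)\Big].
\]
By (S1), \eqref{eq:poincare} and Lemma~\ref{lem:crude}, we have $\|U_j^*G\|_\infty=\|F^*G\|_\infty\le e^{C\ell^2}$ outside an event of probability $e^{-\log^2n}$. So, after averaging over $c$, the first two terms are at most $\mathcal R\delta_{t-1}$ by~\eqref{eq:loo}. In the last two terms, Lemma~\ref{lem:diag}(a) replaces the diagonal blocks by $\gamma_u$ and $\gamma_z$, at cost $\mathcal Rn^{-1/2}$. Summing over $c$ proves the lemma.
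\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:se}}]
We establish the two inequalities
\begin{equation}\label{eq:rec}
\delta_t\le\mathcal R(\delta_{t-1}+\eta_t),\qquad\eta_{t+1}\le\mathcal R\delta_t,\qquad 0\le t<T.
\end{equation}

Let $w=(w_1,w_2)=(u^t_{j,\omega},z_{j,\omega})$. Let $\mathsf w=(\sU_t,\sZ)$ be independent of $w$, and let $\Sigma$ be its covariance matrix, which is real. By (S1) and Lemma~\ref{lem:stein} with $s=t$, every $G\in\mathcal G$ satisfies
\begin{equation}\label{eq:stein}
\E\,\bar w_iG(w)=\sum_{i'=1}^2\Sigma_{ii'}\,\E\,\partial_{i'}G(w)+O\big(\mathcal R(\delta_{t-1}+\eta_t)\big),\qquad i=1,2.
\end{equation}
The Gaussian vector $\mathsf w$ satisfies the same identity without error.

Let $H$ be the real or imaginary part of one of the four test functions of time $t$. It is invariant under a global phase. For $w^{(\nu)}=\sqrt\nu\,w+\sqrt{1-\nu}\,\mathsf w$ with $0<\nu<1$, we have
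\[
\frac{d}{d\nu}\E H(w^{(\nu)})=\re\sum_{i=1}^2\E\Big[\Big(\frac{\bar w_i}{\sqrt\nu}-\frac{\bar{\mathsf w}_i}{\sqrt{1-\nu}}\Big)(\bar\partial_iH)(w^{(\nu)})\Big].
\]
The functions $w\mapsto\E_{\mathsf w}(\bar\partial_iH)(w^{(\nu)})$ belong to $\mathcal G$ by admissibility. Apply~\eqref{eq:stein} to them, and apply the exact identity to $\mathsf w$. The main terms cancel and leave $O(\nu^{-1/2}\mathcal R(\delta_{t-1}+\eta_t))$. Integrating in $\nu$ proves the first inequality in~\eqref{eq:rec}.

For the second, unitarity of $U_j$ and the definition of $\delta_t$ give
\[
n^{-1}\E\lag x,v_j^{t+1}\rag=\alpha+O(\delta_t),\qquad n^{-1}\E\|m_j^t\|^2=\alpha^2+2\tau_{t+1}+O(\delta_t).
\]
The three masks are exchangeable. Hence, for $k\ne j$,
\[
n^{-1}\E\lag m_k^t,m_j^t\rag=n^{-1}\E\lag v_j^{t+1},m_j^t\rag=n^{-1}\E\lag U_jv_j^{t+1},f_t(u_j^t,z_j)\rag=\alpha^2+O(\mathcal R\delta_t).
\]
The last step is Lemma~\ref{lem:stein}, with $\gamma_u=O(\delta_t)$ and $\gamma_z=\alpha+O(\delta_t)$. Expanding the square now gives $n^{-1}\E\|v_j^{t+1}\|^2=\alpha^2+\tau_{t+1}+O(\mathcal R\delta_t)$. This proves~\eqref{eq:rec}.

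Since $\eta_0\le2n^{-1/4}$ and $\ell^5=o(\log n)$, we conclude that $\eta_T\le e^{C\ell^5}n^{-1/4}=n^{-1/4+o(1)}$. Finally, $n^{-1}\lag x,v_j^t\rag$ and $n^{-1}\|v_j^t\|^2$ have gradients of norm $O(\Lambda^2n^{-1/2})$. By~\eqref{eq:poincare}, they are within $n^{-1/2+o(1)}$ of their means in $L^1$.
\end{proof}

\subsection{The mask that was left out: proof of Lemma~\ref{lem:Y}}\label{ss:fresh}
We drop the index $4$. For every $\omega$, expanding $y_\omega$ shows that the $(a,b)$ entry of $\E[(y_\omega-1)U^*e_\omega e_\omega^*U]$ is $n^{-2}x_a\bar x_b$ if $a\ne b$, and zero if $a=b$. This gives the formula for $\E Y$.

Write $X\prec a$ if, for each fixed $A$, we have $\|X\|_{L^{A\log n}}\le a(\log n)^{C(A)}$. This relation is preserved by products and by maxima over polynomially many variables. By~\eqref{eq:poincare}, $\|Uw\|_\infty\prec n^{-1/2}\|w\|$ for each fixed $w$. Hence
\[
\|Y\|=\|\varpi\|_\infty\prec1,\qquad \Xi:=\Lip(\varpi)\le2\kappa\|z\|_\infty\log n\prec\kappa .
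\]
The tail bound for $\|Y\|$ follows.

To prove~\eqref{eq:iso}, write $Y=D^*\Gamma D$ with $\Gamma=F^*\diag(\varpi)F$, and apply~\eqref{eq:poincare} three times.
\begin{itemize}
\item The entry $\Gamma_{ab}$ has mean zero, and its gradient has norm at most $\Xi n^{-1/2}$. So $\max_{a,b}|\Gamma_{ab}|\prec\kappa n^{-1/2}$.
\item For a fixed unit vector $w$, the entry $(\Gamma Dw)_a$ is odd in $D$ and thus has mean zero. Its gradient has norm $O(\max_b|\Gamma_{ab}|+\Xi n^{-1/2})$. So $\|Yw\|_\infty\prec\kappa n^{-1/2}$.
\item The gradient of $\lag w,Yw'\rag$ has norm $O(\|Yw\|_\infty+\|Yw'\|_\infty+\Xi\|Uw'\|_\infty)$. So $\lag w,(Y-\E Y)w'\rag\prec\kappa n^{-1/2}$.
\end{itemize}
This proves~\eqref{eq:iso}. Apply the last bound to the columns of $Q$, and use $\|Q\|_F\le\epsilon\sqrt n$ and $\|(\E Y)e_c\|\le\kappa n^{-1/2}$. Treat $U$ in the same way. We get
\begin{equation}\label{eq:rows}
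\max_c\|Q^*Ye_c\|\prec\kappa\epsilon,\qquad\max_\omega\|b_\omega\|\prec\epsilon,\qquad\text{where } b_\omega=Q^*U^*e_\omega .
\end{equation}

By Theorem~\ref{thm:pisier}, for~\eqref{eq:QYQ} it suffices to bound the expected norm of
\[
\sum_cg_c\,Q^*(\partial_cY)Q=\ii(S-S^*)+\sum_\omega g'_\omega b_\omega b_\omega^*,\qquad S=\sum_cg_c(Q^*Ye_c)(Q^*e_c)^*.
\]
Here the $g_c$ are independent standard Gaussians, and $g'=\sum_cg_c\partial_c\varpi$. Condition on the mask. Theorem~\ref{thm:nck} gives
\[
\E_g\|S\|\lesssim\sqrt{\log n}\,\big(\epsilon\|Y\|+\max_c\|Q^*Ye_c\|\big).
\]
The Gaussian vector $g'$ has covariance at most $\Xi^2I$. By Jensen's inequality, we may replace it by a Gaussian vector with covariance exactly $\Xi^2I$. Since $\sum_\omega b_\omega b_\omega^*\preceq I$, Theorem~\ref{thm:nck} bounds the expected norm of the remaining sum by $C\,\Xi\sqrt{\log n}\max_\omega\|b_\omega\|$. By~\eqref{eq:rows}, both bounds are $\prec\kappa\epsilon$. This proves~\eqref{eq:QYQ}. \qed

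\subsection{Injectivity: proof of Theorem~\ref{thm:inj}}\label{ss:inj}
{\bf\underline{Roadmap}:} The first three masks confine a violating vector to a set of small entropy (Lemma~\ref{lem:net}). The fourth mask then forces it to be nearly sparse (Lemma~\ref{lem:one}). An uncertainty principle excludes sparse vectors.

We use two elementary facts. First, $\|R_jh\|_1\le\sqrt n\,\|h\|$. Second, any vector $w$ is within Euclidean distance $\|w\|_1/\sqrt s$ of an $s$-sparse vector. Define
\[
\mathcal H=\Big\{h:\ \|h\|=1,\ \im\lag x,h\rag=0,\ \sum_{j=1}^3\|R_jh\|_1\le\kappa^{-B}\sqrt n\Big\}.
\]
This set does not depend on $D_4$.

\begin{lemma}\label{lem:net}
For a large absolute constant $B\ge2$, with probability $1-O(1/\kappa)$, the set $\mathcal H$ contains a $\kappa^{-1}$-net of itself with at most $\exp(n\kappa^{-9})$ points.
\end{lemma}
\begin{proof}
Choose $t\lesssim\ell$ with $0.6^t\le\kappa^{-15}$, and put $s=\lceil n\kappa^{-10}\rceil$. By Lemma~\ref{lem:frob}, with the stated probability, $\mathcal T_t$ has at most $s$ singular values above $\kappa^{-2}$.

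Let $\mathcal B$ be the real-linear map on triples given by one step of~\eqref{eq:it} with $f^{\rm tan}$. Put $Rh=(R_1h,R_2h,R_3h)\in\RR^{3n}$. The form of $f^{\rm tan}$ shows that $(I-\mathcal B)(h,h,h)=\mathcal N Rh$ for a real-linear map $\mathcal N$ of bounded norm. Telescoping and taking the first component gives
\[
h=\mathcal T_th+\mathcal MRh,\qquad\|\mathcal M\|\le C^t,
\]
where $\mathcal M$ does not depend on $h$. For $h\in\mathcal H$, the vector $Rh$ is within $\kappa^{5-B}$ of an $s$-sparse vector. Take $B$ so large that $C^t\kappa^{5-B}\le\kappa^{-2}$. Then $\mathcal H$ lies within $2\kappa^{-2}$ of a union of at most $(3n)^s$ real subspaces of dimension at most $2s$. The usual volume bound gives a net of size at most $(3n)^s(C\kappa)^{2s}\le\exp(n\kappa^{-9})$.
\end{proof}

\begin{lemma}\label{lem:one}
Fix a mask $j$, a set $\Omega'$ of frequencies, and a vector $h$ with $\|h\|\le1$ and $|\lag x,h\rag|\le\kappa^{-2}\sqrt n$. Let $J$ index the $s_0=\lfloor n\kappa^{-6}\rfloor$ largest entries of $h$. With probability at least $1-2\exp(-c_0n\kappa^{-8})$,
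\begin{equation}\label{eq:one}
\sum_{\omega\in\Omega'}\big((R_jh)_\omega\big)_+\ge c_0\Big(\|(U_jh_J)_{\Omega'}\|_1+\frac{|\Omega'|}{\sqrt n}\|h_{J^c}\|\Big)-\frac{C\sqrt n}{\kappa}.
\end{equation}
If $h=h_J$, the probability is at least $1-2\exp(-c_0n\kappa^{-4})$.
\end{lemma}
\begin{proof}
We leave the pixels in $J$ out of the signal. Put $x'=x_{J^c}$, $h'=h_{J^c}$ and $z'=U_jx'$. Since $\|x_J\|\le\kappa^{-2}\sqrt n$, replacing $z_j$ by $z'$ changes the left side of~\eqref{eq:one} by at most $\kappa^{-2}\sqrt n$. Also $|\lag x',h'\rag|\le2\kappa^{-2}\sqrt n$.

Condition on the phases in $J$. The modified sum is Lipschitz in the other phases, with constant $\kappa+\sqrt n\|h'\|_\infty\le3\kappa^3$. The constant is $\kappa$ if $h'=0$. By~\eqref{eq:conc}, the sum is within $\sqrt n/\kappa$ of its conditional mean with the stated probabilities.

It remains to bound this mean. The term of frequency $\omega$ is $(X_1+X_2)_+$, where
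\[
X_1=\re\big(\bar z'_\omega(U_jh_J)_\omega\big),\qquad X_2=\re\big(\bar z'_\omega(U_jh')_\omega\big).
\]
In the remaining mask entries and their conjugates, $X_1$ is linear and $X_2$ is quadratic. So they are orthogonal in $L^2$. We have $\E X_1=0$ and $\E X_1^2\ge|(U_jh_J)_\omega|^2/4$. We also have $|\E X_2|\le2\kappa^{-2}n^{-1/2}$ and
\begin{align*}
n^2\,\E X_2^2&\ge\frac14\sum_{a\ne b}|\bar x'_ah'_b+\bar h'_ax'_b|^2\\
&\ge\frac12\big(\|x'\|^2\|h'\|^2-|\lag x',h'\rag|^2\big)-\kappa^2\ \ge\ \frac n4\|h'\|^2-3n\kappa^{-4}.
\end{align*}
By Theorem~\ref{thm:hyper} and the identity $2X_+=|X|+X$,
\[
\E(X_1+X_2)_+\ge c_0\big(|(U_jh_J)_\omega|+n^{-1/2}\|h'\|\big)-C\kappa^{-2}n^{-1/2}.
\]
Summing over $\Omega'$ completes the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:inj}}]
We intersect three events, each of probability $1-O(1/\kappa)$.

First, every $h\in\mathcal H$ satisfies $|\lag x,h\rag|\le\|R_1h\|_1\le\kappa^{-2}\sqrt n$. Condition on the first three masks. By a union bound, \eqref{eq:one} holds with $j=4$ and $\Omega'=\Omega$ at all points of the net from Lemma~\ref{lem:net}.

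Second, the $s_0$-sparse vectors in the unit ball satisfy the hypothesis of Lemma~\ref{lem:one}. They have a deterministic $\kappa^{-1}$-net of size at most $\exp(n\kappa^{-5})$. So~\eqref{eq:one} holds on this net for $j=1,2$, with $\Omega'$ the set of all frequencies.

Third, let $s_1=\lfloor n/\kappa\rfloor$. We have $U_1U_2^*=FD_1D_2^*F^*$, and $D_1D_2^*$ has independent uniform phases. By Theorem~\ref{thm:rv}, every principal submatrix of $U_1U_2^*$ of size at most $2s_1$ has norm at most $1/2$.

Suppose now that a unit vector $h$ with $\im\lag x,h\rag=0$ violates~\eqref{eq:inj}. Then $h\in\mathcal H$. At a nearest point $\widetilde h$ of the first net, the left side of~\eqref{eq:one} is at most $2\sqrt n/\kappa$. Hence $\|\widetilde h_{J^c}\|\lesssim\kappa^{-1}\log n$. So some point $h^\circ$ of the sparse net satisfies $\|h-h^\circ\|\lesssim\kappa^{-1}\log n$. The second event gives
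\[
\|U_jh^\circ\|_1\lesssim\|R_jh^\circ\|_1+\kappa^{-1}\sqrt n\lesssim\kappa^{-1}\sqrt n\log n,\qquad j=1,2.
\]
Thus $U_1h^\circ$ and $U_2h^\circ$ are both within $O(\kappa^{-1/2}\log n)=o(1)$ of $s_1$-sparse vectors. The third event yields
\[
1-o(1)=\|h^\circ\|^2=\lag U_1h^\circ,(U_1U_2^*)\,U_2h^\circ\rag\le\tfrac12+o(1),
\]
which is a contradiction.
\end{proof}

\subsection{Proofs of Lemma~\ref{lem:f} and Proposition~\ref{prop:two}}\label{ss:scalar}
\begin{proof}[{\bf Proof of Lemma~\ref{lem:f}}]
Let $\sX=|\sZ|^2$, a standard exponential variable. Let $\chi:\RR\to[0,1]$ be smooth, compactly supported in $(0,\infty)$, and equal to one on $[1/\varrho,\varrho]$. The constant $\varrho$ will be large.

(a) The function $\varphi(\sX)=\sX-1$ satisfies $\E\varphi=0$, $\E\sX\varphi=1$ and $\E\varphi^2=1$. By density, some smooth compactly supported $\varphi$ satisfies the same two linear constraints and has $\E\varphi^2\le1.2$. Then $f^{\rm lin}$ sends $(\alpha,\tau)$ to
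\[
\tau'=\tfrac12\alpha^2\,\E\sX(\varphi-1)^2+\tfrac12\tau\,\E\varphi^2 .
\]
The number $\E\sX(\varphi-1)^2$ is positive. Take $\bar\tau=1.25\,\E\sX(\varphi-1)^2$.

(c) Put $\psi(\sX)=\chi(\sX)/(\sX\,\E\chi)$. Then $\E\sX\psi=1$, and $\E(\sX\psi)^2\le1.1$ for large $\varrho$. We have $f^{\rm tan}=(1-|z|^2\psi)u-\psi z^2\bar u$. So $\E\,\partial_uf^{\rm tan}=0$. For $\alpha=0$ we also get $\E\bar\sZ f^{\rm tan}=0$ and $\E|f^{\rm tan}|^2=\tau\,(2\E(\sX\psi)^2-1)\le1.2\tau$.

(b) Let $\sU=\sZ+\sqrt\tau\zeta$, and put $\sigma=\tau/(1+\tau)$, $\sM=\sU/(1+\tau)$ and $\sN=\sZ-\sM$. The Gaussians $\sM$ and $\sN$ are independent, with variances $1-\sigma$ and $\sigma$. Define
\[
\Psi_0(u,z)=\frac u{|u|}\Big(|z|^2-\frac{|u|^2}{(1+\tau)^2}-\sigma\Big),\qquad\Psi=\chi(|u|^2)\,\chi(|z|^2)\,\Psi_0 .
\]
At $(\sU,\sZ)$, the bracket equals $2\re(\bar\sM\sN)+|\sN|^2-\sigma$. Therefore
\[
\E\bar\sN\Psi_0=\sigma\,\E|\sM|=\tfrac12\sigma\sqrt{\pi(1-\sigma)},\qquad\E|\Psi_0|^2=\sigma(2-\sigma),\qquad\E|\Psi_0|^4\lesssim\sigma^2 .
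\]
By Cauchy--Schwarz, $\sigma^{-1}\E|\Psi-\Psi_0|^2\to0$ as $\varrho\to\infty$, uniformly over $\tau\in(0,\bar\tau]$. Set
\[
f^{[\tau]}(u,z)=\frac u{1+\tau}+b\Big(\Psi(u,z)-\frac{a\,u}{1+\tau}\Big),\qquad a=\frac{\E\bar\sM\Psi}{1-\sigma},\qquad b=\frac\sigma{\E\bar\sN\Psi}.
\]
For fixed large $\varrho$, the numbers $a,b$ and the derivatives of $\Psi$ are bounded uniformly in $\tau$. So $f=f^{[\tau]}$ is admissible with a uniform constant.

By construction, $\E\bar\sM f=1-\sigma$ and $\E\bar\sN f=\sigma$. Since $\sZ=\sM+\sN$ and $\sqrt\tau\zeta=\tau\sM-\sN$, we obtain
\[
\E\bar\sZ f=1,\qquad\tau\,\E\,\partial_uf=\sqrt\tau\,\E\bar\zeta f=\tau(1-\sigma)-\sigma=0.
\]
Moreover, $2\tau'=\E|f-\sZ|^2\le|b|^2\E|\Psi|^2-\sigma$. With $\Psi_0$ in place of $\Psi$, the right side equals
\[
\tau\Big(\frac4\pi(2-\sigma)-(1-\sigma)\Big)\le\Big(\frac8\pi-1\Big)\tau<1.55\,\tau .
\]
Hence $\tau'\le0.8\tau$ for large $\varrho$. Finally $\tau'>0$, because $\sZ$ is not a function of $\sU$ and $|\sZ|$.
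\end{proof}

\begin{proof}[{\bf Proof of Proposition~\ref{prop:two}}]
For a unit vector, each pattern sums to one. So the two patterns define a real-analytic map from $\mathbb{CP}^{n-1}$ to an affine space of the same real dimension $2n-2$. Its rank is maximal on an open set of full measure. If the maximal rank is less than $2n-2$, the constant rank theorem shows that the fibers through points of this set have positive dimension. Otherwise, suppose that a point of full rank is alone in its fiber. Its image is then a regular value with exactly one preimage. But the domain is a closed manifold and the map is not onto, so its degree modulo two is zero. This is a contradiction.
\end{proof}

\section{Conclusion}
We have shown that $(3+o(1))n$ coded diffraction measurements allow exact recovery of a flat signal in polynomial time. Several questions remain. The first is whether three masks alone suffice. Our argument would need an operator norm bound in place of Lemma~\ref{lem:frob}, after removing the signal direction. The second concerns discrete masks. We used continuous phases to differentiate and to obtain the symmetries (S1)--(S3), so binary or octanary masks need further work. The third is whether PhaseLift itself succeeds on flat signals with a constant number of masks. We have also not treated noise, or signals less flat than~\eqref{eq:flat}.

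\section*{Appendix: important technical ingredients}
Here $\theta$ is uniform on a torus of any dimension, and the $g_c$ are independent standard real Gaussians, independent of $\theta$. All constants are absolute.

\begin{theorem}[Maurey--Pisier inequality~\cite{P86}]\label{thm:pisier}
Let $\Phi(\theta)$ be smooth, with values in a finite-dimensional normed space. For $q\ge1$,
\[
\big\|\,\|\Phi-\E\Phi\|\,\big\|_{L^q}\le C\,\Big\|\,\big\|\textstyle\sum_cg_c\,\partial_c\Phi\big\|\,\Big\|_{L^q}.
\]
In particular, if $\Phi$ takes values in $\RR^k$ with $k\le4$, then
\begin{equation}\tag{A.1}\label{eq:poincare}
\|\Phi-\E\Phi\|_{L^q}\le C\sqrt q\,\big\|\,|\nabla\Phi|\,\big\|_{L^q}.
\end{equation}
A real $\sigma$-Lipschitz function $\Phi$ satisfies
\begin{equation}\tag{A.2}\label{eq:conc}
\mathbb P(|\Phi-\E\Phi|\ge t)\le2\exp(-c_0t^2/\sigma^2).
\end{equation}
\end{theorem}
The statement in~\cite{P86} is for Gaussian inputs. To pass to the torus, write each phase as $2\pi$ times the normal distribution function of a Gaussian variable. This map has a bounded derivative, which the contraction principle removes.

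\begin{theorem}[Matrix Gaussian series~\cite{T12}]\label{thm:nck}
For fixed $n\times n$ matrices $M_c$ with $n\ge2$,
\[
\E\Big\|\sum_cg_cM_c\Big\|\le C\sqrt{\log n}\,\max\Big\{\Big\|\sum_cM_cM_c^*\Big\|,\Big\|\sum_cM_c^*M_c\Big\|\Big\}^{1/2}.
\]
\end{theorem}

\begin{theorem}[Moment comparison]\label{thm:hyper}
A polynomial $X$ of degree at most two in the variables $e^{\pm\ii\theta_c}$ satisfies $\|X\|_{L^2}\le C\|X\|_{L^1}$.
\end{theorem}
Hypercontractivity on the circle~\cite{W80} tensorizes and gives $\|X\|_{L^4}\le C\|X\|_{L^2}$. H\"older's inequality then gives the statement.

\begin{theorem}[Rudelson--Vershynin~\cite{RV08}]\label{thm:rv}
For $s\le n$, let $\Phi$ be the largest norm of a principal submatrix of $F\diag(e^{\ii\theta_c})F^*$ of size at most $s$. Then $\E\Phi\le C\sqrt{s/n}\,\log^2n$. Moreover, $\mathbb P(\Phi\ge\E\Phi+t)\le2\exp(-c_0t^2n/s)$.
\end{theorem}
For random signs, the bound on the mean is~\cite[Lemma 12.36]{FR13} applied to the columns of $F$. The contraction principle, applied to real and imaginary parts, extends it to uniform phases. The tail bound is~\eqref{eq:conc}, since $\Phi$ is $\sqrt{s/n}$-Lipschitz.

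\begin{thebibliography}{99}
\small
\bibitem{AFWZ20} E.~Abbe, J.~Fan, K.~Wang, and Y.~Zhong. Entrywise eigenvector analysis of random matrices with low expected rank. {\em Annals of Statistics}, 48(3), 2020.

\bibitem{BR17} S.~Bahmani and J.~Romberg. Phase retrieval meets statistical learning theory: a flexible convex relaxation. In {\em AISTATS}, 2017.

\bibitem{BCM14} A.~S. Bandeira, Y.~Chen, and D.~G. Mixon. Phase retrieval from power spectra of masked signals. {\em Information and Inference}, 3(2), 2014.

\bibitem{BHX25} Z.~Bao, Q.~Han, and X.~Xu. A leave-one-out approach to approximate message passing. {\em Annals of Applied Probability}, 2025.

\bibitem{CJWX26} J.-F. Cai, Z.~Jin, T.~Wu, and R.~Xia. Stable recovery and benign overparameterized landscapes for phase retrieval from coded diffraction patterns. {\em arXiv:2609.30825}, 2026.

\bibitem{CESV13} E.~J. Cand\`es, Y.~C. Eldar, T.~Strohmer, and V.~Voroninski. Phase retrieval via matrix completion. {\em SIAM Journal on Imaging Sciences}, 6(1), 2013.

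\bibitem{CLS15} E.~J. Cand\`es, X.~Li, and M.~Soltanolkotabi. Phase retrieval from coded diffraction patterns. {\em Applied and Computational Harmonic Analysis}, 39(2), 2015.

\bibitem{CLS15b} E.~J. Cand\`es, X.~Li, and M.~Soltanolkotabi. Phase retrieval via Wirtinger flow: theory and algorithms. {\em IEEE Transactions on Information Theory}, 61(4), 2015.

\bibitem{C09} S.~Chatterjee. Fluctuations of eigenvalues and second order Poincar\'e inequalities. {\em Probability Theory and Related Fields}, 143, 2009.

\bibitem{CFL18} P.~Chen, A.~Fannjiang, and G.-R. Liu. Phase retrieval with one or two diffraction patterns by alternating projections with the null initialization. {\em Journal of Fourier Analysis and Applications}, 24, 2018.

\bibitem{CC17} Y.~Chen and E.~J. Cand\`es. Solving random quadratic systems of equations is nearly as easy as solving linear systems. {\em Communications on Pure and Applied Mathematics}, 70(5), 2017.

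\bibitem{DB22} R.~Dudeja and M.~Bakhshizadeh. Universality of linearized message passing for phase retrieval with structured sensing matrices. {\em IEEE Transactions on Information Theory}, 68(11), 2022.

\bibitem{DLS23} R.~Dudeja, Y.~M. Lu, and S.~Sen. Universality of approximate message passing with semirandom matrices. {\em Annals of Probability}, 51(5), 2023.

\bibitem{F12} A.~Fannjiang. Absolute uniqueness of phase retrieval with random illumination. {\em Inverse Problems}, 28(7), 2012.

\bibitem{FR13} S.~Foucart and H.~Rauhut. {\em A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.

\bibitem{GS18} T.~Goldstein and C.~Studer. PhaseMax: convex phase retrieval via basis pursuit. {\em IEEE Transactions on Information Theory}, 64(4), 2018.

\bibitem{GKK17} D.~Gross, F.~Krahmer, and R.~Kueng. Improved recovery guarantees for phase retrieval from coded diffraction patterns. {\em Applied and Computational Harmonic Analysis}, 42(1), 2017.

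\bibitem{HW26} M.~Huang and T.~Wang. The Gauss--Newton method for phase retrieval from coded diffraction patterns. {\em arXiv:2610.18021}, 2026.

\bibitem{L22} S.~Ling. Near-optimal performance bounds for orthogonal and permutation group synchronization via spectral methods. {\em Applied and Computational Harmonic Analysis}, 60, 2022. arXiv:2008.05341.

\bibitem{MWCC20} C.~Ma, K.~Wang, Y.~Chi, and Y.~Chen. Implicit regularization in nonconvex statistical estimation: gradient descent converges linearly for phase retrieval, matrix completion, and blind deconvolution. {\em Foundations of Computational Mathematics}, 20, 2020.

\bibitem{MDXMW21} J.~Ma, R.~Dudeja, J.~Xu, A.~Maleki, and X.~Wang. Spectral method for phase retrieval: an expectation propagation perspective. {\em IEEE Transactions on Information Theory}, 67(2), 2021.

\bibitem{MP17} J.~Ma and L.~Ping. Orthogonal AMP. {\em IEEE Access}, 5, 2017.

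\bibitem{MLKZ20} A.~Maillard, B.~Loureiro, F.~Krzakala, and L.~Zdeborov\'a. Phase retrieval in high dimensions: statistical and computational phase transitions. In {\em NeurIPS}, 2020.

\bibitem{MV21} M.~Mondelli and R.~Venkataramanan. Approximate message passing with spectral initialization for generalized linear models. In {\em AISTATS}, 2021.

\bibitem{P86} G.~Pisier. Probabilistic methods in the geometry of Banach spaces. In {\em Probability and Analysis}, Lecture Notes in Mathematics 1206. Springer, 1986.

\bibitem{RSF19} S.~Rangan, P.~Schniter, and A.~K. Fletcher. Vector approximate message passing. {\em IEEE Transactions on Information Theory}, 65(10), 2019.

\bibitem{RV08} M.~Rudelson and R.~Vershynin. On sparse reconstruction from Fourier and Gaussian measurements. {\em Communications on Pure and Applied Mathematics}, 61(8), 2008.

\bibitem{T12} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. {\em Foundations of Computational Mathematics}, 12(4), 2012.

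\bibitem{WZF24} T.~Wang, X.~Zhong, and Z.~Fan. Universality of approximate message passing algorithms and tensor networks. {\em Annals of Applied Probability}, 34(4), 2024.

\bibitem{W80} F.~B. Weissler. Logarithmic Sobolev inequalities and hypercontractive estimates on the circle. {\em Journal of Functional Analysis}, 37(2), 1980.

\bibitem{ZB18} Y.~Zhong and N.~Boumal. Near-optimal bounds for phase synchronization. {\em SIAM Journal on Optimization}, 28(2), 2018.
\end{thebibliography}
\end{document}
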